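\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\dist}{\textnormal{\textsf{dist}}}
\newcommand{\dem}{\textnormal{\textsf{dem}}}
\newcommand{\vol}{\textnormal{\textsf{vol}}}

\begin{document}

\begin{titlepage}
\title{Tight Flow-Cut Gaps for Directed Okamura-Seymour Instances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
How far apart can multicommodity flows and cuts be in a directed planar graph whose terminals all lie on one face? In undirected graphs, the Okamura-Seymour theorem says that the maximum concurrent flow equals the sparsest cut. The directed case was posed by Sidiropoulos and is one motivation for the recent characterization of the distances in such graphs by Chen and Tan.

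We determine both standard versions of the directed gap up to constant factors. For $n$-vertex instances, the worst-case gap between sparsest cut and maximum concurrent flow is $\Theta(\log n)$, and the worst-case gap between minimum multicut and maximum multicommodity flow is $\Theta(\log\log n)$. The previous upper bounds, which hold for all planar digraphs, were $O(\log^3 n)$ and $O(\log^2 n)$.

Both lower bounds come from one planar network in which the same edges can be used in series or in parallel, depending on how far a path may drift sideways. The upper bounds are efficient rounding algorithms based on the Monge property. By planar duality, we also obtain an $\Omega(\log\log n)$ integrality gap for the standard LP relaxation of Directed Steiner Tree in planar digraphs.
\end{abstract}
\end{titlepage}

\tableofcontents
\newpage

\section{Introduction}

This paper determines the flow-cut gap of directed Okamura-Seymour instances. Such an \emph{instance} consists of
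\begin{itemize}
\item an $n$-vertex digraph $G$ with edge capacities $c(e)\ge 0$, drawn without crossings in a closed disc;
\item a set $T$ of $k$ vertices on the boundary of the disc, called \emph{terminals}; and
\item a demand $\dem(s,t)\ge0$ for each ordered pair of distinct terminals.
\end{itemize}
Pairs with positive demand are called \emph{demand pairs}. An edge set $F$ \emph{separates} $(s,t)$ iff $G\setminus F$ has no directed path from $s$ to $t$. We write $c(F)$ for the capacity of $F$ and $\dem(F)$ for the total demand it separates. There are two standard gaps in directed graphs \cite{CK09,KS21}.
\begin{itemize}
\item The \emph{sparsest cut gap} is the ratio of $\min_F c(F)/\dem(F)$ to the \emph{maximum concurrent flow}, which is the largest $\alpha$ such that $\alpha$ times all the demands can be routed simultaneously.
\item The \emph{multicut gap} is the ratio of the minimum capacity of a \emph{multicut}, an edge set separating all demand pairs, to the \emph{maximum multicommodity flow}, which is the largest total amount of flow that can be routed between demand pairs.
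\end{itemize}
All flows are fractional. There are three reasons to study these gaps.

First, the undirected case is classical. Okamura and Seymour \cite{OS81} proved that its sparsest cut gap is $1$, and the gap remains constant with vertex capacities \cite{LMM15}. Sidiropoulos asked for the directed gap at a FOCS 2022 workshop, as reported by Chen and Tan \cite{CT24}. The undirected theorem is closely tied to the fact that the Monge property characterizes the distances between terminals. Chen and Tan extended this characterization to directed instances, which makes it natural to hope for a constant directed gap.

Second, these instances are a test case for planar digraphs. In general digraphs both gaps are $\tilde\Omega(n^{1/7})$ \cite{CK09}. In planar digraphs, Kawarabayashi and Sidiropoulos \cite{KS21} bounded the sparsest cut gap by $O(\log^3 n)$ and the multicut gap by $O(\log^2 n)$. We know of no better published bounds when the terminals are on one face, and of no published super-constant lower bound for planar digraphs. By comparison, the multicut gap of undirected planar graphs is constant \cite{KPR93}, and a recent preprint shows the same for their sparsest cut gap \cite{Ope26}.

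Third, cuts in a planar digraph are networks in its dual, so the question also concerns directed network design. The standard LP relaxation of Directed Steiner Tree has integrality gap $O(\log^2k)$ in planar digraphs with $k$ terminals \cite{CJKZZ24}, and one may ask whether this gap is constant.

\subsection{Our Results}

Our main result settles the sparsest cut gap. In particular, the Okamura-Seymour theorem has no directed analogue, even up to a constant factor.

\begin{theorem}\label{thm:sparse}
Every $n$-vertex directed Okamura-Seymour instance has sparsest cut gap $O(\log n)$. There are $n$-vertex instances with sparsest cut gap $\Omega(\log n)$, in which moreover the graph is acyclic and the sources and sinks lie on two disjoint arcs of the boundary.
\end{theorem}

The multicut gap is also unbounded, but it is exponentially smaller.

\begin{theorem}\label{thm:multi}
Every directed Okamura-Seymour instance with $k$ terminals has multicut gap $O(\log\log k)$. There are $n$-vertex instances with multicut gap $\Omega(\log\log n)$, in which moreover each demand pair consists of two consecutive terminals.
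\end{theorem}

Both upper bounds are proved by polynomial-time randomized rounding, so they give approximation algorithms with the same ratios. The planar duals of the instances in Theorem~\ref{thm:multi} give the following.

\begin{corollary}\label{cor:dst}
The standard LP relaxation of Directed Steiner Tree has integrality gap $\Omega(\log\log n)$ in $n$-vertex planar digraphs, even when the root and all terminals lie on one face.
\end{corollary}

\textbf{Remark.} Since $k\le n$, Theorem~\ref{thm:multi} is tight as a function of either parameter. Theorem~\ref{thm:sparse} is tight as a function of $n$. We do not know whether its upper bound can be replaced by $O(\log k)$.

\paragraph{Related Work.}
Exact flow-cut theorems are known for directed instances whose sources and sinks are in a suitable non-crossing position \cite{DG72}, and for acyclic instances satisfying an Eulerian condition (see \cite{NI89} and \cite[Chapter 74]{Sch03}). Our acyclic instances are not Eulerian. Directed gaps in graphs of bounded treewidth or pathwidth are studied in \cite{MSS18,SSS19,AF26}. Chekuri and Jain \cite{CJ26} extended the bounds of \cite{KS21} to vertex capacities. See \cite{BS26} for recent upper bounds in general digraphs, and \cite{LTY26} for an efficient construction of the realizations of \cite{CT24}.

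\subsection{Technical Overview}

\subsubsection*{Why the directed case is different}

Consider two rows of downward edges of unit length, one above the other. All other edges have length zero and infinite capacity, and no edge points left. A path that goes straight down crosses both rows, so for this path the rows are in series. Now add two bypasses as in a Wheatstone bridge, which is also the network of Braess's paradox. One bypass, at the left end, skips the upper row. The other, at the right end, skips the lower row. For a path that travels the whole width, the rows are in parallel: the distance is halved and the capacity is doubled.

Iterating this $m$ times gives a network that we call a \emph{slab}. Each $j\le m$ has its own amount of sideways drift, at which the distance across the slab is about $2^{-j}$ and the capacity per unit width is about $2^j$. We place demands that match this capacity at every scale $j$. Each scale alone consumes a constant fraction of the whole network, so routing all of them needs congestion $\Omega(m)$. The demands separated by a cut, however, form a geometric series whose largest term is at most the capacity of the cut.

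For the multicut gap, we stack $\Theta(2^m)$ slabs whose horizontal units double from one to the next. A demand path must descend, drifting to the right, and then return to the left. It pays $\Omega(1)$ at each of the $m$ scales. On the other hand, a suitable random path avoids any cheap cut with positive probability.

\subsubsection*{Rounding, and paying for sharing only once}

The Monge property reduces both upper bounds to separating terminals from \emph{prefixes} of the boundary. We do this by repeatedly cutting at two random thresholds of a function and discarding the vertices in between. As in Bartal's ball growing \cite{Bar96}, the loss on an edge is logarithmic in the number of steps that threaten to cut it (see \cite{AGGNT19} for this way of counting). With a binary search over the prefixes, only $O(\log k)$ steps threaten an edge. This gives the loss $O(\log\log k)$, much as in Seymour's recursive region growing \cite{Sey95}.

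The usual reduction from sparsest cut to multicut \cite{Shm97} treats $O(\log n)$ distance scales separately, and would give $O(\log n\log\log k)$. By Theorem~\ref{thm:multi}, the loss at a single scale cannot be made constant. We show instead that each edge suffers a large loss at essentially one scale. This scale is its \emph{hub radius}: the smallest radius within which it is reached from two terminals and reaches a terminal between them. Below this scale, the boundary intervals that threaten the edge all pass over a common terminal. Above it, the edge behaves like a terminal itself. In both cases the Monge property bounds the number of threats. To keep an interval from interfering with distant edges, we damp its function by the distance to the interval. This is analogous to the use of the distance to the terminal set as a local scale in extension problems \cite{CKR05,LN05}.

\section{Preliminaries}

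Paths are directed, $\log$ has base $2$, and we assume $k\ge4$. We assume that each demand pair is joined by a path. Otherwise the sparsest cut and the concurrent flow are both zero, and the pair is irrelevant to multicuts.

\paragraph{Lengths and duality.}
Given edge lengths $x_e\ge0$, let $\dist(u,v)$ be the directed distance from $u$ to $v$, and let $\vol(x)=\sum_e c(e)x_e$ be the \emph{volume}. By LP duality,
\begin{align}
\text{maximum concurrent flow}&=\min_x\ \frac{\vol(x)}{\sum_{s,t}\dem(s,t)\,\dist(s,t)},\label{eq:conc}\\
\text{maximum multicommodity flow}&=\min\{\vol(x):\ \dist(s,t)\ge1\text{ for all demand pairs}\}.\label{eq:total}
\end{align}
For the upper bounds we may assume that all distances are finite. Indeed, we can make $G$ strongly connected inside the disc by adding edges of capacity zero and very large length.

For the lower bounds we use \emph{free} edges, which have length zero and infinite capacity and contribute nothing to the volume. Replacing infinity by a sufficiently large number affects none of our bounds. A path is \emph{free} iff all its edges are.

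\paragraph{Crossing paths.}
Number the terminals $t_1,\dots,t_k$ along the boundary. If $a\le b\le i\le j$, then every walk joining $t_a$ and $t_i$ shares a vertex with every walk joining $t_b$ and $t_j$, even if the walks ignore edge directions. Exchanging the ends of two shortest paths at a common vertex gives the \emph{Monge property}
\begin{equation}\label{eq:monge}
\dist(t_a,t_j)+\dist(t_b,t_i)\le \dist(t_a,t_i)+\dist(t_b,t_j).
\end{equation}

\section{Preparation: Prefix Distances, Hub Radii, and Trimming}

In this section we fix an instance and edge lengths $x$.

\subsection{Prefix distances and hub radii}

For an integer $1\le a\le k$, define the \emph{prefix distance}
\[\varphi_a(v)=\min_{b\le a}\dist(t_b,v).\]
We extend it to real $a\in[1,k]$ by linear interpolation, and to $a<1$ by $\varphi_a(v)=\varphi_1(v)+1-a$. As a function of $a$, it is continuous, non-increasing and unbounded above. It satisfies $\varphi_a(v)\le\varphi_a(u)+\dist(u,v)$, and $\varphi_a(t_i)=0$ for $a\ge i$.

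An instance has four \emph{views}, obtained by choosing whether to reverse the numbering of the terminals, and whether to reverse all edges and demand pairs. The views have the same cuts.

\begin{observation}\label{obs:views}
For every ordered pair of distinct terminals at distance $D$, there is a view in which the pair is $(t_s,t_i)$ with $\varphi_s(t_i)\ge D/2$.
\end{observation}
\begin{proof}
Choose the numbering so that the pair is $(t_s,t_i)$ with $s<i$. For all $a\le s$ and $j\ge i$, \eqref{eq:monge} gives $D\le\dist(t_a,t_i)+\dist(t_s,t_j)$. So either $\varphi_s(t_i)\ge D/2$, or $\min_{j\ge i}\dist(t_s,t_j)\ge D/2$. Reversing both the edges and the numbering turns the second case into the first.
\end{proof}

\begin{observation}\label{obs:dom}
Let $i\le i'$ be terminal indices, and let $a,a'\le i$ be real. Then
\[|\varphi_a(t_i)-\varphi_{a'}(t_i)|\ \ge\ |\varphi_a(t_{i'})-\varphi_{a'}(t_{i'})|.\]
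\end{observation}
\begin{proof}
By monotonicity and the definition of the extension, it suffices to consider integers $1\le a<a'\le i$ and to show that
\[\varphi_a(t_{i'})+\varphi_{a'}(t_i)\le\varphi_a(t_i)+\varphi_{a'}(t_{i'}).\]
Let $b\le a$ attain $\varphi_a(t_i)$, and let $b'\le a'$ attain $\varphi_{a'}(t_{i'})$. If $b'\le b$, then $\varphi_a(t_{i'})\le\dist(t_{b'},t_{i'})$ and $\varphi_{a'}(t_i)\le\dist(t_b,t_i)$, and we are done. Otherwise $b<b'\le i\le i'$. The left side is then at most $\dist(t_b,t_{i'})+\dist(t_{b'},t_i)$, and \eqref{eq:monge} applies.
\end{proof}

We define the \emph{hub radius} of a vertex $v$ as
\[r(v)=\min_{b\le i\le b'}\ \max\{\dist(t_b,v),\ \dist(v,t_i),\ \dist(t_{b'},v)\}.\]

\begin{observation}\label{obs:hub}
For every vertex $v$, there is a terminal $t_i$ with $\dist(v,t_i)\le r(v)$ such that $|\varphi_a(v)-\varphi_a(t_i)|\le r(v)$ for all $a$.
\end{observation}
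\begin{proof}
Let $b\le i\le b'$ attain $r(v)$. Then $\varphi_a(t_i)\le\varphi_a(v)+r(v)$. It suffices to prove the other inequality for integers $1\le a\le k$. If $a\ge b$, then $\varphi_a(v)\le r(v)$. If $a<b$, then a path attaining $\varphi_a(t_i)$ meets the union of a shortest $t_b$-$v$ path and a shortest $t_{b'}$-$v$ path. From the common vertex, we reach $v$ with additional length at most $r(v)$.
\end{proof}

\subsection{Cutting at two thresholds: trimming}

Fix a parameter $\beta\ge2$. Let $Z$ be the average of two independent random variables in $[0,1]$ whose tail probabilities at $z$ are $(1-z)^2$ and $(1-z)^\beta$, respectively.

To \emph{trim} a subgraph $K$ with a function $g:V(G)\to\mathbb R$, we draw fresh independent copies $Z^-,Z^+$ of $Z$, and set
\[\theta^-=2-Z^-\in[1,2],\qquad \theta^+=5+Z^+\in[5,6].\]
A vertex $v$ is \emph{low} if $g(v)\le\theta^-$, \emph{high} if $g(v)>\theta^+$, and \emph{middle} otherwise. We \emph{cut} every edge $(u,v)$ of $K$ such that $g(u)\le\theta<g(v)$ for some $\theta\in\{\theta^-,\theta^+\}$. We then remove from $K$ the cut edges, and the middle vertices with their incident edges. Only cut edges are put in the output.

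Consider a path in $K$ with no cut edge. If its first vertex is low, then all its vertices are low. If its last vertex is high, then all its vertices are high.

\begin{claim}\label{clm:trim}
Suppose that subgraphs are trimmed in turn with functions $g_1,g_2,\dots$ that are fixed in advance. Each subgraph may depend on earlier outcomes, but a removed edge never returns. Let $e=(u,v)$, and let $J$ be a set of at most $N$ indices with $g_j(v)-g_j(u)\le\delta$ for all $j\in J$, where $\delta\ge 0$. Then, for each $p\in\{2,\beta\}$,
\[\Pr[e\text{ is cut in some step }j\in J]\le 4p\,\delta\, N^{1/p}.\]
\end{claim}
\begin{proof}
If $Y$ has tail $(1-z)^p$ on $[0,1]$, then the density of $Y/2$ at any real $z$ is at most $2p\Pr[Y/2\ge z]^{1-1/p}$. By Jensen's inequality, this bound is preserved when an independent variable is added. So the density of $Z$ at $z$ is at most $2p\Pr[Z\ge z]^{1-1/p}$.

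Let $A_j$ be the probability that $e$ is in the $j$-th trimmed subgraph. Condition on this event, and let $q_j$ be the probability that step $j$ removes $e$. The threshold $\theta^+$ can cut $e$ only if $g_j(v)>5$, in which case $v$ is never low. Then $e$ is removed whenever $\theta^+\ge g_j(u)$, because it is cut or has a middle endpoint. Hence $\theta^+$ cuts $e$ with probability at most
\[2p\,\delta\Pr[\theta^+\ge g_j(u)]^{1-1/p}\le 2p\,\delta\, q_j^{1-1/p}.\]
The same bound holds for $\theta^-$ by symmetry. Since $e$ is removed at most once, $\sum_jA_jq_j\le1$. By H\"older's inequality, $\sum_{j\in J}A_jq_j^{1-1/p}\le\sum_{j\in J}(A_jq_j)^{1-1/p}\le N^{1/p}$.
\end{proof}

\section{Completing the Proof of Theorem~\ref{thm:sparse}}

\subsection{Cuts at one scale, and slabs}

The upper bound rests on the following lemma.

\begin{lemma}\label{lem:scale}
For every $\lambda>0$, there is a random edge set $F$ that always separates all pairs $(t_s,t_i)$ with $\varphi_s(t_i)>6\lambda$, such that every edge $e=(u,v)$ with $x_e\le\lambda/10$ satisfies
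\[
\Pr[e\in F]\le
\begin{cases}
O(x_e/\lambda)&\text{if } r(u)\le\lambda/4,\\
O\big(x_e/\lambda+x_e\log k/r(u)\big)&\text{if } r(u)>\lambda/4.
\end{cases}
\]
\end{lemma}

Both lower bounds rest on the next lemma.

\begin{lemma}\label{lem:slab}
Let $m\ge1$, let $1=w_0<w_1<\dots<w_m$ be powers of two with $w_{j+1}\ge32w_j$, and let $W$ be a positive multiple of $w_m$. There is a digraph with capacities and lengths, called a \emph{slab}, that is drawn without crossings in a rectangle and has \emph{ports} $p_0,\dots,p_W$ on the top side and $q_0,\dots,q_W$ on the bottom side, both from left to right, such that:
\begin{itemize}
\item[\textnormal{(S1)}] there are free paths from $p_y$ to $p_{y+1}$, from $q_y$ to $q_{y+1}$, and from $q_y$ to $p_y$, and there is no path from a port to a port of smaller index;
\item[\textnormal{(S2)}] the volume is $4W$, and there are at most $8w_m^4W$ vertices;
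\item[\textnormal{(S3)}] for each $j$, every path from $p_y$ to $q_{y'}$ with $y'-y\le w_j$ has length at least $2^{-j}$; and
\item[\textnormal{(S4)}] every edge set $F$ satisfies $\sum_{j=0}^m2^jw_j\,b_j(F)\le2c(F)$, where $b_j(F)$ is the number of multiples $y\in[0,W)$ of $w_j$ such that $F$ separates $(p_y,q_{y+w_j})$.
\end{itemize}
Moreover, the slab has an acyclic subgraph that satisfies \textnormal{(S2)--(S4)}.
\end{lemma}

We first derive the theorem, and then prove the two lemmas.

\subsubsection*{Proof of Theorem~\ref{thm:sparse} using Lemmas~\ref{lem:scale} and~\ref{lem:slab}}

\paragraph{Upper bound.}
Let $x$ be optimal in \eqref{eq:conc}. Call a number $\lambda=2^z$, $z\in\mathbb Z$, a \emph{scale} iff some demand pair has distance in $[16\lambda,32\lambda)$. For each scale, obtain $x^\lambda$ from $x$ by setting all lengths below $\lambda/(8n)$ to zero. This decreases each distance, and hence each hub radius, by at most $\lambda/8$. Apply Lemma~\ref{lem:scale} to $x^\lambda$ in all four views, and let $F_\lambda$ be the union of the four sets. By Observation~\ref{obs:views}, $F_\lambda$ separates every pair whose original distance is at least $16\lambda$. Therefore
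\begin{equation}\label{eq:dem}
\sum_\lambda\lambda\cdot\dem(F_\lambda)\ge\frac1{32}\sum_{s,t}\dem(s,t)\,\dist(s,t).
\end{equation}

Fix a view and an edge $e=(u,v)$. We bound the sum of $\lambda\Pr[e\text{ is cut at scale }\lambda]$ over all scales. The scales $\lambda>8nx_e$ contribute nothing, since $x^\lambda_e=0$. The scales $\lambda<10x_e$ contribute at most $20x_e$ in total. For the remaining $O(\log n)$ scales we use Lemma~\ref{lem:scale}, whose first term contributes $O(x_e)$ per scale. Its second term appears only if the hub radius $r^\lambda(u)$ under $x^\lambda$ exceeds $\lambda/4$. In that case $\lambda<4r(u)$ and $r^\lambda(u)\ge r(u)/2$. So the second terms contribute at most
\[\sum_{\lambda<4r(u)}\lambda\cdot O\Big(\frac{x_e\log k}{r(u)}\Big)=O(x_e\log k).\]
Summing over views and edges gives $\mathbb E\big[\sum_\lambda\lambda\, c(F_\lambda)\big]\le O(\log n)\cdot\vol(x)$. By \eqref{eq:dem} and \eqref{eq:conc}, for some outcome and some scale, $c(F_\lambda)/\dem(F_\lambda)$ is at most $O(\log n)$ times the maximum concurrent flow.

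\paragraph{Lower bound.}
Take the acyclic subgraph in Lemma~\ref{lem:slab} with $w_j=32^j$ and $W=w_m$. For each $j$ and each multiple $y\in[0,W)$ of $w_j$, set $\dem(p_y,q_{y+w_j})=2^jw_j$. By (S4), $\dem(F)\le2c(F)$ for every $F$. By (S3), each $j$ contributes at least $W$ to the denominator in \eqref{eq:conc}, so by (S2) the maximum concurrent flow is at most $4/(m+1)$. The gap is thus at least $(m+1)/8$, and there are at most $8\cdot32^{5m}$ vertices. \qed

\subsection{Proof of Lemma~\ref{lem:scale}}

By scaling the lengths, we assume that $\lambda=1$.

\paragraph{Pivots.}
A \emph{pivot} is a pair $(a,o)$ of a real number and a terminal index. We scan the indices in the order $i=k,k-1,\dots,1$. If some existing pivot $(a,o)$ has $3\le\varphi_a(t_i)\le4$, we assign $i$ to it. Otherwise, we choose $a$ with $\varphi_a(t_i)=7/2$, create the pivot $(a,i)$, and assign $i$ to it. In both cases, the pivot $(a,o)$ assigned to $i$ satisfies
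\begin{equation}\label{eq:assigned}
a<i\le o\qquad\text{and}\qquad 3\le\varphi_a(t_i)\le4.
\end{equation}
Let $(a_1,o_1),(a_2,o_2),\dots$ be the pivots in order of creation, so that $o_1>o_2>\cdots$. There are at most $k$ of them.

\begin{claim}\label{clm:pack}
For every index $i$ and every $L\ge0$, at most $2L+1$ pivots $(a,o)$ satisfy both $a\le i\le o$ and $\varphi_a(t_i)\le L$.
\end{claim}
\begin{proof}
Let $(a,o)$ and $(a',o')$ be two such pivots with $o<o'$. Since a new pivot was created when $o$ was scanned, $|\varphi_a(t_o)-\varphi_{a'}(t_o)|>1/2$. By Observation~\ref{obs:dom}, $|\varphi_a(t_i)-\varphi_{a'}(t_i)|>1/2$. So the values $\varphi_a(t_i)$ lie in $[0,L]$ and are more than $1/2$ apart.
\end{proof}

\paragraph{The algorithm.}
In step $0$, we choose $\theta$ uniformly in $[0,1/4]$, cut all edges $(u,v)$ with $\varphi_k(u)\le\theta<\varphi_k(v)$, and remove all vertices $v$ with $\varphi_k(v)>\theta$. In step $j=1,2,\dots$, we trim the remaining graph with the function
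\[g_j(v)=\frac{\varphi_{a_j}(v)}{1+\psi_j(v)},\qquad\text{where}\quad\psi_j(v)=\min\{\dist(v,t_i):\ a_j\le i\le o_j\}.\]
All distances are measured in the original graph, and $\beta=\log k$. The set $F$ consists of all cut edges.

\paragraph{Separation.}
Let $\varphi_s(t_i)>6$, so that $s<i$. Suppose that a path $P$ from $t_s$ to $t_i$ avoids $F$. Since $\varphi_k(t_s)=0$, step $0$ removes no vertex of $P$. By \eqref{eq:assigned}, the function of the pivot assigned to $i$ has a value in $[3,4]$ at $t_i$, so $t_i$ is removed in that step at the latest. Let $j$ be the first step that removes a vertex of $P$. Then $o_j\ge i$, the whole path is present at the start of step $j$, and it has a middle vertex.

If $a_j\ge s$, then $g_j(t_s)=0$, so all vertices of $P$ are low. If $a_j<s$, then $\psi_j(t_i)=0$ and $g_j(t_i)\ge\varphi_s(t_i)>6$, so all vertices of $P$ are high. Both cases are contradictions.

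\paragraph{The probability of cutting an edge.}
Fix $e=(u,v)$ with $x_e\le1/10$. Step $0$ cuts it with probability at most $4x_e$. If $\varphi_k(u)>1/4$, then $e$ takes part in no other step. So we assume that $\dist(t_f,u)\le1/4$ for some index $f$.

Say that step $j\ge1$ \emph{threatens} $e$ iff $g_j(u)\le6$ and $g_j(v)>1$. No other step $j\ge1$ can cut $e$. For a threatening step, write $\Lambda_j=\varphi_{a_j}(u)$ and $h=1+\psi_j(u)$. We have $\varphi_{a_j}(v)\le\Lambda_j+x_e$ and $1+\psi_j(v)\ge h-x_e$. So $g_j(v)>1$ implies
\begin{equation}\label{eq:Lambda}
\Lambda_j\ge\psi_j(u)+4/5,
\end{equation}
and $\Lambda_j\le6h$ implies
\[
g_j(v)-g_j(u)\le\frac{\Lambda_j+x_e}{h-x_e}-\frac{\Lambda_j}{h}
=\frac{x_e(h+\Lambda_j)}{h(h-x_e)}\le\frac{7x_e}{0.9h}\le\frac{47x_e}{\Lambda_j}.
\]
For $L=1,2,4,\dots$, let $J_L$ be the set of threatening steps with $L/2\le\Lambda_j<L$. By \eqref{eq:Lambda}, these sets contain all threatening steps. Claim~\ref{clm:trim} applies to each subset of $J_L$ with $\delta=94x_e/L$.

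\paragraph{Case 1: $r(u)\le1/4$.}
Let $t_i$ be given by Observation~\ref{obs:hub} for $u$, and let $j^*$ be the step of the pivot assigned to $i$. By \eqref{eq:assigned}, $\psi_{j^*}(u)\le1/4$ and $11/4\le\varphi_{a_{j^*}}(u)\le17/4$. Hence $2<g_{j^*}(u)<5$, and $u$ is removed in step $j^*$ at the latest.

Let $j\in J_L$ with $j\le j^*$, so that $o_j\ge i$. By \eqref{eq:Lambda}, $\varphi_{a_j}(t_i)\ge\Lambda_j-1/4>0$, which gives $a_j<i$. Also $\varphi_{a_j}(t_i)\le L+1/4\le2L$. By Claim~\ref{clm:pack}, there are at most $4L+1$ such steps. Claim~\ref{clm:trim} with $p=2$ now gives
\[\Pr[e\in F]\le4x_e+\sum_LO\Big(\frac{x_e}{L}\sqrt L\Big)=O(x_e).\]

\paragraph{Case 2: $r(u)>1/4$.}
We first show that $|J_L|\le4L+1$ whenever $L\le r(u)$. Let $j\in J_L$. Since $\varphi_f(u)\le1/4<\Lambda_j$, we have $a_j<f$. By \eqref{eq:Lambda}, there is an index $i_j\in[a_j,o_j]$ with $\dist(u,t_{i_j})<L$. Since $\varphi_{i_j}(u)\le\Lambda_j$, there is an index $b\le i_j$ with $\dist(t_b,u)<L$. If $i_j\le f$, then the triple $b\le i_j\le f$ would show that $r(u)<L$. So $i_j>f$.

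Let $i$ be the smallest of the indices $i_j$, $j\in J_L$. Then every $j\in J_L$ satisfies
\[a_j<f<i\le o_j\qquad\text{and}\qquad\varphi_{a_j}(t_i)\le\Lambda_j+\dist(u,t_i)<2L,\]
and Claim~\ref{clm:pack} gives $|J_L|\le4L+1$.

We apply Claim~\ref{clm:trim} with $p=2$ when $L\le r(u)$, and with $p=\log k$ and $N=k$ when $L>r(u)$. This gives
\[\Pr[e\in F]\le4x_e+\sum_{L\le r(u)}O\Big(\frac{x_e}{\sqrt L}\Big)+\sum_{L>r(u)}O\Big(\frac{x_e\log k}{L}\Big)=O\Big(x_e+\frac{x_e\log k}{r(u)}\Big),\]
which completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:slab}}

Set $L_j=2^jw_j$ and $H=2^mL_m$. Note that $L_m\ge64$ and $H=4^mw_m\le w_m^2$. Each edge will be either free or \emph{special}. A special edge has capacity $1/H$ and length $2/H$.

\paragraph{Blocks.}
Every vertex has an integer \emph{abscissa}. A \emph{block of order $j$} has width $L_j$. It has a \emph{top path} and a \emph{bottom path}, which are free, run from left to right, and have one vertex at each abscissa. Their ends are the four \emph{corners} of the block. The top left corner is its \emph{entry}, and the bottom right corner is its \emph{exit}. We use two operations.
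\begin{itemize}
\item A \emph{row} is formed by placing blocks side by side, and identifying the two right corners of each block with the two left corners of the next. No other vertices are identified.
\item Rows of equal width are \emph{stacked} by adding a free edge, called a \emph{connector}, from each vertex on the bottom path of a row to the vertex of equal abscissa on the top path of the next row.
\end{itemize}
A block of order $0$ consists of its two paths, each a single edge, and a special edge from its entry to its exit. A block of order $j+1$ consists of two stacked rows of $L_{j+1}/L_j$ blocks of order $j$, and two free edges called \emph{bypasses of order $j+1$}. The left bypass goes from the top left corner of the upper row to that of the lower row. The right bypass goes from the bottom right corner of the upper row to that of the lower row. The new block takes its top path from the upper row and its bottom path from the lower row. See Figure~\ref{fig:block}. Its drawing is planar, with both paths on the outside.

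\begin{figure}[h]
\centering
\begin{tikzpicture}[>=stealth,scale=0.95]
\foreach \y in {0,1.7}{
  \foreach \x in {0,2,4,6}{
    \fill[gray!20] (\x+0.1,\y+0.06) rectangle (\x+1.9,\y+0.94);
    \node at (\x+1,\y+0.5) {\small order $j$};
    \draw[->] (\x,\y)--(\x+1.93,\y);
    \draw[->] (\x,\y+1)--(\x+1.93,\y+1);}
  \foreach \x in {0,2,4,6,8}{\fill (\x,\y) circle (1.6pt); \fill (\x,\y+1) circle (1.6pt);}}
\foreach \x in {0,0.5,...,8}{\draw[->] (\x,1.7)--(\x,1.05);}
\draw[->,very thick] (0,2.7) to[bend right=65] node[left]{\small bypass} (-0.06,1);
\draw[->,very thick] (8,1.7) to[bend left=65] node[right]{\small bypass} (8.06,0);
\node[above] at (0,2.7) {\small entry};
\node[below] at (8,0) {\small exit};
\end{tikzpicture}
\caption{A block of order $j+1$. All edges shown are free.\label{fig:block}}
\end{figure}

A block of order $j$ has $2^jL_j$ special edges. We define the \emph{upper part} of a block as the set of vertices that can be reached from its top path by free edges of the block.

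\begin{observation}\label{obs:block}
Let $Q$ be a block.
\begin{itemize}
\item[\textnormal{(a)}] For every block $B$ inside $Q$, there are free paths in $Q$ from the entry of $Q$ to the entry of $B$, and from the exit of $B$ to the exit of $Q$.
\item[\textnormal{(b)}] The upper part of $Q$ is disjoint from its bottom path.
\end{itemize}
\end{observation}
\begin{proof}
Both statements are clear for order $0$. Let $Q$ have order $j+1$. Its entry reaches the top paths of both rows by free edges, and the bottom paths of both rows reach its exit by free edges. This gives (a) by induction.

For (b), let $X$ be the union of the upper parts of the blocks of order $j$ in $Q$. It contains the top paths of both rows, and by induction it avoids their bottom paths. A vertex shared by two of these blocks is a top corner of both or a bottom corner of both, so no free edge of these blocks leaves $X$. The connectors between the rows and the right bypass start outside $X$, and the left bypass ends in $X$. Hence $X$ contains the upper part of $Q$.
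\end{proof}

\paragraph{The slab.}
We stack $L_m$ rows of blocks of order $m$, each row spanning the abscissae $0,\dots,2HW$. At each abscissa divisible by $L_m$, we add free \emph{up edges} that join the $2L_m$ corners of these blocks into a path from the bottom of the slab to its top. They are drawn between neighboring blocks or beside connectors, and create no crossings. The ports $p_y$ and $q_y$ are the vertices of abscissa $2Hy$ on the topmost and bottommost paths.

For each $j$, the blocks of order $j$ are arranged in a grid. It has $H/2^j$ horizontal \emph{bands}, numbered $0,1,\dots$ from the top, and \emph{columns} of width $L_j$. The \emph{level} of an abscissa is the largest $l\le m$ such that $L_l$ divides it. A bypass of order $l$ lies at an abscissa of level at least $l$.

No edge decreases the abscissa, and $L_m$ divides $2H$, so (S1) holds. There are $2H^2W$ blocks of order $0$, and they contain all vertices, so (S2) holds. Without the up edges, each edge either increases the abscissa or points downward. This is the required acyclic subgraph, since our proof of (S4) will not use up edges.

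\paragraph{Proof of (S3).}
For a vertex $v$ in a block of order $j$ in band $\rho$, set $\pi_j(v)=\rho$ if $v$ is in the upper part of the block, and $\pi_j(v)=\rho+1$ otherwise. By Observation~\ref{obs:block}(b), this is consistent at shared corners. It equals $0$ at the top of the slab and $H/2^j$ at the bottom.

A special edge increases $\pi_j$ by at most $1$. A free edge inside a block of order $j$ does not increase it. Neither does a connector between two bands, or an up edge. So the only free edges that can increase $\pi_j$ are bypasses of order greater than $j$. Moreover, for $l\ge j$,
\begin{equation}\label{eq:pi}
|\pi_j(v)-2^{l-j}\pi_l(v)|\le2^{l-j},
\end{equation}
since both terms lie in $[2^{l-j}\rho,\,2^{l-j}(\rho+1)]$ when $v$ is in band $\rho$ of order $l$.

Let $P$ be a path from $p_y$ to $q_{y'}$ with $y'-y\le w_j$, and let $S$ be its number of special edges. The vertices of $P$ at a given abscissa form a subpath with no special edge. If the abscissa has level $l$, then $\pi_l$ does not increase along this subpath. So for $l>j$, the net increase of $\pi_j$ along it is at most $2^{l-j+1}$, by \eqref{eq:pi}. Outside these subpaths, only special edges increase $\pi_j$. The path visits at most $2Hw_j/L_l+1$ abscissae of level $l$. Therefore
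\[
\frac H{2^j}\le S+\sum_{l=j+1}^m2^{l-j+1}\Big(\frac{2Hw_j}{L_l}+1\Big)
\le S+\frac H{2^j}\Big(4\sum_{l>j}\frac{w_j}{w_l}+\frac4{L_m}\Big)
\le S+\frac H{2^j}\Big(\frac4{31}+\frac1{16}\Big).
\]
Thus $S\ge H/2^{j+1}$, and $P$ has length at least $2^{-j}$.

\paragraph{Proof of (S4).}
A \emph{$j$-interval} is an interval $[y,y+w_j]\subseteq[0,W]$ with $w_j\mid y$.

\begin{claim}\label{clm:paths}
For every $j$-interval $[y,y+w_j]$, there are $HL_j$ paths from $p_y$ to $q_{y+w_j}$, no two of which share a special edge.
\end{claim}
\begin{proof}
Let $h=H/2^j$. Between the two ports, the blocks of order $j$ form $h$ bands and $2h$ columns. We build one \emph{chain} of such blocks from each block in band $0$ and in the first $h$ columns.

Suppose that the current block $B$ of a chain is in band $\rho$, and that its right side has abscissa $\xi$, of level $l\ge j$. Let $Q$ be the block of order $l$ containing $B$. Its right side is also at $\xi$, and the exit of $B$ has a free path to the exit of $Q$. If $Q$ is in the last band of order $l$, then its exit is on the bottommost path, and the chain ends.

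Otherwise, let $Q''$ be the block of order $l$ directly below $Q$, and let $Q'$ be the right neighbor of $Q''$. Since $\xi$ has level exactly $l$, the blocks $Q''$ and $Q'$ lie in the same row, so the entry of $Q'$ is the top right corner of $Q''$. A connector joins the exit of $Q$ to this vertex. We let the next block $B'$ of the chain be the block of order $j$ in the next column and in band $\rho+2^{l-j}$. It lies in $Q'$, so by Observation~\ref{obs:block}(a) there is a free path from the exit of $B$ to the entry of $B'$.

The band increases at each step, so a chain has at most $h$ blocks and stays within the first $2h-1$ columns. The shift $2^{l-j}$ depends only on the column, so the map $B\mapsto B'$ is injective, and its image avoids band $0$. Hence no block is in two chains.

By Observation~\ref{obs:block}(a), each of the $2^jL_j$ special edges of a block of order $j$ lies on an entry-exit path whose other edges are free. We concatenate such paths along each chain, and extend them along the topmost and bottommost paths to the two ports. This gives $h\cdot2^jL_j=HL_j$ paths as required.
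\end{proof}

We may assume that $F$ has no free edge. Call a $j$-interval $[y,y+w_j]$ \emph{blocked} iff $F$ separates $(p_y,q_{y+w_j})$. By Claim~\ref{clm:paths}, the edges of $F$ between the abscissae $2Hy$ and $2H(y+w_j)$ then have capacity at least $L_j=2^jw_j$. Any two intervals are nested or have disjoint interiors, so the maximal blocked intervals account for disjoint subsets of $F$. The intervals inside a maximal blocked $j$-interval contribute at most
\[\sum_{i\le j}\frac{w_j}{w_i}\cdot2^iw_i\le2\cdot2^jw_j\]
to the left side of (S4). Summing over the maximal blocked intervals proves (S4). \qed

\section{The Multicut Gap: Proof of Theorem~\ref{thm:multi}}

\subsection{Upper bound: binary search over prefixes}

Take optimal lengths in \eqref{eq:total} and multiply them by $13$. By Observation~\ref{obs:views}, it suffices to find, in each view, a random edge set that separates all pairs $(t_s,t_i)$ with $\varphi_s(t_i)>6$ and contains each edge $e$ with probability $O(x_e\log\log k)$. This remaining task does not use planarity. It has the nested demand structure of the triangle-cast problem, for which an $O(\log k)$ bound is given in \cite{CKKV15} (see also \cite{CM17}).

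We use a recursive procedure on a subgraph $K$ and an interval $I$ of integers, starting with $G$ and $\{1,\dots,k\}$. If $I$ is empty, we stop. Otherwise, we trim $K$ with $\varphi_a$, where $a$ is a median of $I$. We then recurse on the low vertices with $\{a'\in I:a'<a\}$, and on the high vertices with $\{a'\in I:a'>a\}$. The depth is at most $N=\lceil\log(k+1)\rceil$, and we set $\beta=\max\{2,\log N\}$.

Let $\varphi_s(t_i)>6$, and suppose that a path $P$ from $t_s$ to $t_i$ has no cut edge. Consider a call with $P\subseteq K$ and $s\in I$, such as the first one. If $a\ge s$, then $t_s$ is low, and so is all of $P$. If $a\le s$, then $t_i$ is high, and so is all of $P$. So $a\ne s$, and one of the two recursive calls again has $P\subseteq K$ and $s\in I$. This cannot continue forever, so $P$ does not exist.

Now fix $e=(u,v)$. If $\varphi_a(u)\le3$, then $u$ is never high for $a$, and otherwise it is never low. So all calls that can contain $e$ lie on one branch of the recursion, which does not depend on the random choices. Claim~\ref{clm:trim} with $\delta=x_e$ and $p=\beta$ shows that $e$ is cut with probability at most $8\beta x_e=O(x_e\log\log k)$.

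\subsection{Lower bound: stacking the slabs}\label{sec:stack}

Fix $m\ge1$, and set
\[w_j=32^{2^j-1},\qquad U=w_m,\qquad R=2\log U=10(2^m-1),\qquad M=2^RU=U^3.\]
For $0\le h<R$, \emph{layer $h$} is the slab of Lemma~\ref{lem:slab} with $W=M/2^h$, with all capacities multiplied by $2^h$. We place the layers one below another, and identify each port $q_{2y}$ of a layer with the port $p_y$ of the next layer.

For $0\le h\le R$ and each multiple $y\in[0,M]$ of $2^h$, let $z(h,y)$ be the vertex that is the port $p_{y/2^h}$ of layer $h$ (if $h<R$) and the port $q_{y/2^{h-1}}$ of layer $h-1$ (if $h>0$). These vertices form \emph{line $h$}. On each line $h\ge1$, we add \emph{back edges} from $z(h,y+2^h)$ to $z(h,y)$, of capacity $2^h$ and length $1$. They are drawn just below layer $h-1$, and create no crossings.

The terminals are $t_{i+1}=z(0,iU)$ for $0\le i\le U^2$, and the demand pairs are $(t_{i+1},t_i)$ for $1\le i\le U^2$. This is a directed Okamura-Seymour instance. By (S2), it has at most $16U^7$ vertices, so $\log\log n\le m+O(1)$. Each layer has volume $4M$, and the back edges on a line have volume $M$, so the total volume is $5MR$.

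\begin{claim}\label{clm:far}
Every demand pair has distance at least $m/6$.
\end{claim}

\begin{claim}\label{clm:costly}
Every multicut has capacity at least $MR/160$.
\end{claim}

By Claim~\ref{clm:far} and \eqref{eq:total}, the maximum multicommodity flow is at most $30MR/m$. So the multicut gap is at least $m/4800=\Omega(\log\log n)$. It remains to prove the two claims.

\begin{proof}[Proof of Claim~\ref{clm:far}]
Let $\Gamma(\sigma)=\ln\log(2+\sigma)$ on $[0,U]$, and extend it by $\Gamma(\sigma)=0$ for $\sigma<0$ and $\Gamma(\sigma)=\Gamma(U)$ for $\sigma>U$. This function is non-decreasing and $1$-Lipschitz.

Consider a path from $z(0,a+U)$ to $z(0,a)$, and give $z(h,y)$ the potential $\Gamma((y-a)/2^h)$. The potential drops from $\Gamma(U)\ge m\ln2$ to $0$ along the path. Split the path at the vertices of the lines, so that each piece is a back edge or lies in one layer. As $(\ln2)/4>1/6$, it suffices to show that the drop along each piece is at most $4$ times its length.

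A back edge has length $1$, and the potential drops by at most $1$ along it. By (S1), a piece inside a layer does not decrease $y$. If it ends on its starting line or on the line above, then the potential does not drop.

The remaining pieces go from some $z(h,y)$ to some $z(h+1,y')$. We may assume that $y>a$, as otherwise the potential starts at $0$. Let
\[\sigma=\min\{U,\ (y-a)/2^h\}\qquad\text{and}\qquad\delta=(y'-y)/2^h\ge0.\]
The potential starts at $\Gamma(\sigma)$ and ends at a value of at least $\Gamma((\sigma+\delta)/2)$. It does not drop if $\delta\ge\sigma$, so let $\delta<\sigma$. The drop is at most
\[\Gamma(\sigma)-\Gamma(\sigma/2)\le\frac{\log(2+\sigma)-\log(2+\sigma/2)}{\log(2+\sigma/2)}\le\frac1{\log(2+\sigma/2)}\le\frac2{\log(2+\sigma)}.\]
Let $j$ be least with $\sigma\le w_j$. By (S3), the piece has length at least $2^{-j}$. Finally, $\log(2+\sigma)\ge2^{j-1}$. This is clear for $j\le1$, and for $j\ge2$ it follows from $\log\sigma>\log w_{j-1}=5(2^{j-1}-1)$. So the drop is at most $4\cdot2^{-j}$.
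\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:costly}]
Let $F$ be a multicut with no free edge. Let $F_h$ be its part in layer $h$, and let $F'_h$ be its set of back edges on line $h$. We describe a random route between a demand pair.

Choose $\tau$ uniformly in $\{R/2+1,\dots,R\}$, and independently a real $Y$ uniformly in $[M/4,M/2]$. For $1\le s\le R$, let $j(s)$ be the largest $j$ with $w_j\le2^{s/2}$. Since $2\log w_j=10(2^j-1)$, each value $j$ is taken for at most $10\cdot2^j$ values of $s$. For $0\le h<\tau$, let $\ell_h=2^hw_{j(\tau-h)}$. Then
\[2\sum_{h<\tau}\ell_h\le2\cdot2^\tau\sum_{s\ge1}2^{-s/2}\le5\cdot2^\tau.\]
Let $y_h$ be the least multiple of $\ell_h$ that is at least $Y+2(\ell_0+\dots+\ell_{h-1})$. Let $a$ be the multiple of $2^\tau$ in $(Y-2\cdot2^\tau,\,Y-2^\tau]$. Since $U=2^{R/2}$ divides $2^\tau$, the pair $(z(0,a+U),z(0,a))$ is a demand pair. We have
\[a+U\le y_0,\qquad y_h+\ell_h\le y_{h+1},\qquad y_{\tau-1}+\ell_{\tau-1}\le a+7\cdot2^\tau,\]
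and all these positions lie in $[0,M]$, since $2^\tau\le M/32$.

After division by $2^h$, the interval $[y_h,y_h+\ell_h]$ is a $j(\tau-h)$-interval of layer $h$. We claim that either one of these $\tau$ intervals is blocked in its layer, or $F$ contains one of the seven back edges from $z(\tau,a+7\cdot2^\tau)$ to $z(\tau,a)$. Otherwise, starting at $z(0,a+U)$, we could cross the layers through these intervals, using the free paths of (S1) to move right between them. We could then follow the seven back edges, and go up to $z(0,a)$ by a free path. This route would avoid $F$.

Given $\tau$, the position $y_h$ takes any one value with probability at most $4\ell_h/M$. Likewise, a given back edge on line $\tau$ is among the seven with probability at most $28\cdot2^\tau/M$. The union bound and (S4) give
\begin{align*}
1&\le\frac2R\sum_\tau\bigg(\frac{28\,c(F'_\tau)}M+\frac4M\sum_{h<\tau}2^hw_{j(\tau-h)}\,b_{j(\tau-h)}(F_h)\bigg)\\
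&\le\frac2{MR}\bigg(28\sum_\tau c(F'_\tau)+40\sum_h2^h\sum_{j=0}^m2^jw_j\,b_j(F_h)\bigg)\\
&\le\frac2{MR}\bigg(28\sum_\tau c(F'_\tau)+80\sum_hc(F_h)\bigg)\ \le\ \frac{160\,c(F)}{MR}.\qedhere
\end{align*}
\end{proof}

\section{Passing to the Planar Dual: Proof of Corollary~\ref{cor:dst}}

In Directed Steiner Tree, we seek a cheapest set of arcs that contains a path from a given root to each terminal. The standard LP relaxation seeks the cheapest fractional arc capacities that support a unit flow from the root to each terminal separately.

\paragraph{The instance.}
Let $G$ be the connected plane graph of Section~\ref{sec:stack}. Multiply its lengths by $6/m$, so that every demand pair has distance at least $1$ and the volume is $30MR/m$. For each $i<k$, draw an auxiliary edge between $t_i$ and $t_{i+1}$ above $G$, and let $f_i$ be the face just below it. Let $f_0$ be the outer face.

The vertices of our instance are the faces of this drawing. The root is $f_0$, and the terminals are $f_1,\dots,f_{k-1}$. For an edge with ends $u$ and $v$, let $(u,v)^*$ denote the dual arc that crosses it with $u$ on its right. For each edge $e=(u,v)$ of $G$, we include the arc $(u,v)^*$ with cost $c(e)$, and the arc $(v,u)^*$ with cost $0$. We omit the duals of the auxiliary edges. This merges the dual faces around $t_1,\dots,t_k$ into one face, which is incident to all of $f_0,\dots,f_{k-1}$. The instance has $O(U^7)$ vertices.

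\paragraph{Integral solutions.}
Take a simple path from $f_0$ to $f_i$, and close it by crossing the auxiliary edge from $f_i$ up to $f_0$. The resulting cycle has $t_{i+1}$ on its right and $t_i$ on its left. So every path in $G$ from $t_{i+1}$ to $t_i$ contains an edge $(u,v)$ such that $(u,v)^*$ is on the dual path. Hence every solution yields a multicut of the same cost, which is at least $MR/160$ by Claim~\ref{clm:costly}.

\paragraph{A fractional solution.}
For each edge $e=(u,v)$ of $G$, give capacity $\min\{1,x_e\}$ to $(u,v)^*$ and capacity $1$ to $(v,u)^*$. The cost is at most $30MR/m$.

To check feasibility for $f_i$, let $\pi(v)=\min\{1,\dist(t_{i+1},v)\}$. Send $\max\{0,\pi(v)-\pi(u)\}$ units along every dual arc $(u,v)^*$, including those across auxiliary edges. The differences of $\pi$ sum to zero around each face, so this is a circulation. It respects the capacities on the arcs of our instance. Since the topmost path is free, $\pi(t_j)=0$ for $j>i$ and $\pi(t_j)=1$ for $j\le i$. So the only flow across auxiliary edges is one unit from $f_i$ to $f_0$, and the rest of the circulation is a unit flow from $f_0$ to $f_i$.

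The integrality gap is therefore at least $m/4800=\Omega(\log\log n)$. \qed

\begin{thebibliography}{CKKV15}

\bibitem[AGG$^+$19]{AGGNT19}
I.~Abraham, C.~Gavoille, A.~Gupta, O.~Neiman, and K.~Talwar.
Cops, robbers, and threatening skeletons: Padded decomposition for minor-free graphs.
\emph{SIAM J. Comput.}, 2019.

\bibitem[AF26]{AF26}
S.~An and A.~Filtser.
Directed low diameter decomposition for structured digraphs.
arXiv:2606.31560, 2026.

\bibitem[Bar96]{Bar96}
Y.~Bartal.
Probabilistic approximation of metric spaces and its algorithmic applications.
In \emph{FOCS}, 1996.

\bibitem[BS26]{BS26}
G.~Bodwin and L.~Samborska.
Improved upper bounds for the directed flow-cut gap.
arXiv:2604.03412, 2026.

\bibitem[CKR05]{CKR05}
G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani.
Approximation algorithms for the 0-extension problem.
\emph{SIAM J. Comput.}, 2005.

\bibitem[CJ26]{CJ26}
C.~Chekuri and R.~Jain.
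Node-weighted multicut in planar digraphs.
arXiv:2601.20038, 2026.

\bibitem[CJK$^+$24]{CJKZZ24}
C.~Chekuri, R.~Jain, S.~Kulkarni, D.~W. Zheng, and W.~Zhu.
From directed Steiner tree to directed polymatroid Steiner tree in planar graphs.
arXiv:2407.01904, 2024.

\bibitem[CKKV15]{CKKV15}
C.~Chekuri, S.~Kamath, S.~Kannan, and P.~Viswanath.
Delay-constrained unicast and the triangle-cast problem.
In \emph{ISIT}, 2015.

\bibitem[CM17]{CM17}
C.~Chekuri and V.~Madan.
Approximating multicut and the demand graph.
In \emph{SODA}, 2017.

\bibitem[CT24]{CT24}
Y.~Chen and Z.~Tan.
Paths and intersections: Characterization of quasi-metrics in directed Okamura-Seymour instances.
arXiv:2410.19246, 2024.

\bibitem[CK09]{CK09}
J.~Chuzhoy and S.~Khanna.
Polynomial flow-cut gaps and hardness of directed cut problems.
\emph{J. ACM}, 2009.

\bibitem[DG72]{DG72}
H.~Diaz and G.~de~Ghellinck.
Multicommodity maximum flow in planar networks (the D-algorithm approach).
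CORE discussion paper, 1972.

\bibitem[KS21]{KS21}
K.~Kawarabayashi and A.~Sidiropoulos.
Embeddings of planar quasimetrics into directed $\ell_1$ and polylogarithmic approximation for directed sparsest-cut.
In \emph{FOCS}, 2021. arXiv:2111.07974.

\bibitem[KPR93]{KPR93}
P.~Klein, S.~Plotkin, and S.~Rao.
Excluded minors, network decomposition, and multicommodity flow.
In \emph{STOC}, 1993.

\bibitem[LTY26]{LTY26}
H.~Le, H.~Tierno, and S.~Yang.
Planar embedding of Okamura-Seymour quasimetrics in polynomial time with an application to distributed SSSP.
arXiv:2606.31192, 2026.

\bibitem[LMM15]{LMM15}
J.~R. Lee, M.~Mendel, and M.~Moharrami.
A node-capacitated Okamura-Seymour theorem.
\emph{Math. Program.}, 2015.

\bibitem[LN05]{LN05}
J.~R. Lee and A.~Naor.
Extending Lipschitz functions via random metric partitions.
\emph{Invent. Math.}, 2005.

\bibitem[MSS18]{MSS18}
F.~M\'emoli, A.~Sidiropoulos, and V.~Sridhar.
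Quasimetric embeddings and their applications.
\emph{Algorithmica}, 2018.

\bibitem[NI89]{NI89}
H.~Nagamochi and T.~Ibaraki.
On max-flow min-cut and integral flow properties for multicommodity flows in directed networks.
\emph{Inform. Process. Lett.}, 1989.

\bibitem[OS81]{OS81}
H.~Okamura and P.~D. Seymour.
Multicommodity flows in planar graphs.
\emph{J. Combin. Theory Ser. B}, 1981.

\bibitem[Ope26]{Ope26}
OpenAI.
Planar graph metrics embed into $L_1$ with constant distortion.
Preprint, github.com/openai/math, 2026.

\bibitem[SSS19]{SSS19}
A.~Salmasi, A.~Sidiropoulos, and V.~Sridhar.
On constant multi-commodity flow-cut gaps for directed minor-free graphs.
In \emph{SODA}, 2019. arXiv:1711.01370.

\bibitem[Sch03]{Sch03}
A.~Schrijver.
\emph{Combinatorial Optimization: Polyhedra and Efficiency}.
Springer, 2003.

\bibitem[Sey95]{Sey95}
P.~D. Seymour.
Packing directed circuits fractionally.
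\emph{Combinatorica}, 1995.

\bibitem[Shm97]{Shm97}
D.~B. Shmoys.
Cut problems and their application to divide-and-conquer.
In \emph{Approximation Algorithms for NP-hard Problems}. PWS, 1997.

\end{thebibliography}

\end{document}
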